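# A Gaussian scaling limit for abelian Higgs and $\mathbb Z_q$ lattice gauge theories on $\mathbb Z^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the compact abelian Higgs model with Wilson action on $\mathbb Z^4$, for matter of arbitrary charge $q$, together with its limiting case, $\mathbb Z_q$ lattice gauge theory. At every point of the phase diagram where the pressure is differentiable in the gauge coupling, we show that the rescaled field strength converges to a multiple of the free Maxwell field plus an independent white noise. The couplings are fixed and need not be small or large. The weight of the Maxwell field is the difference of two stiffness constants, and it also determines the pointwise asymptotics of the plaquette correlations. We prove that it is positive in a range of parameters, which for large $q$ includes an intermediate phase of the $\mathbb Z_q$ theory.

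## 1. Introduction

This article concerns the large-scale behavior of the electromagnetic field in the compact abelian Higgs model on $\mathbb Z^4$ and in $\mathbb Z_q$ lattice gauge theory. Our main result identifies the scaling limit of the field strength at fixed couplings, everywhere in the phase diagram except at first-order transitions. The limit is always Gaussian and rotation invariant. As one consequence, a theory with a finite gauge group can have a free photon in its scaling limit.

A Coulomb phase, described at long distances by free electromagnetism, was predicted for these models in [5, 6]. Massless phases were established in [9, 15] for the Villain action, with [9] also covering $\mathbb Z_q$ for large $q$. See [16] for the pure $U(1)$ theory with Wilson action, and [10] for finer Wilson loop bounds. These works do not identify a scaling limit. Gaussian limits are known when the couplings diverge as the lattice spacing tends to zero: see [14] for the three-dimensional pure theory and [1, 20] for Higgs models, where the limit is massive. At fixed coupling, the closest result is due to Driver [3]. It concerns the pure $U(1)$ theory and closed test forms (the "current sector"). There the reference measure is invariant under continuous shifts of the gauge field. This invariance is lost in the presence of matter, and has no counterpart for a finite group. To our knowledge, no scaling limit with a non-zero Maxwell component was known at fixed couplings in either case.

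We now make the setting precise. Fix an integer $q\ge1$. For $\kappa\in[0,\infty)$, let $\sigma_\kappa$ be the probability measure on $\mathbb T=\mathbb R/2\pi\mathbb Z$ with density proportional to $e^{\kappa\cos qt}$, and let $\sigma_\infty$ be uniform on the multiples of $2\pi/q$. A configuration $\theta$ assigns an angle to each edge, and $\theta_p$ is its circulation around the plaquette $p$. For $\beta>0$, we study the Gibbs measures associated with
$$\exp\Big(\beta\sum_p\cos\theta_p\Big)\prod_e\sigma_\kappa(\mathrm d\theta(e)).\tag{1.1}$$
For $0<\kappa<\infty$ this is the fixed-length Higgs model of charge $q$ in unitary gauge, and for $\kappa=\infty$ it is $\mathbb Z_q$ gauge theory. The value $\kappa=0$ will serve for comparison.

The pressure is convex in $\beta$. We call $(\beta,\kappa)$ *regular* if the pressure is differentiable in $\beta$ at that point. For each $\kappa$, this excludes at most countably many $\beta$. Continuous transitions are not excluded.

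The field strength is $j(p)=\beta\sin\theta_p$, and we write $j(a)=\sum_pa(p)j(p)$. A plaquette is a pair $(x,I)$ of a base point and two coordinate directions. For a square-integrable $2$-form $f$ on $\mathbb R^4$, set
$$f_N(x,I)=N^2\int_{(x+[0,1)^4)/N}f_I(z)\,\mathrm dz .\tag{1.2}$$
Let $\Pi$ be the orthogonal projection in $L^2$ onto closed $2$-forms. The free Maxwell field is the centered Gaussian field with variance $\|\Pi f\|^2$.

In Section 3 we define two constants $\rho^+$ and $\rho^-$. They measure the free energy cost of an infinitesimal constant background field under wired and free boundary conditions, and are variants of the helicity modulus of [22]. Let $(\beta,\kappa)$ be regular and let $\mu$ be any translation-invariant Gibbs measure. In Theorem 6.1 we prove that, under $\mu$,
$$j(f_N)\ \xrightarrow{\text{law}}\ \mathcal N\big(0,\ (u-\rho^+)\|f\|^2+\alpha\|\Pi f\|^2\big),\qquad u=\beta\mu[\cos\theta_p],\quad\alpha=\rho^+-\rho^- ,\tag{1.3}$$
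where both coefficients are non-negative. Theorem 6.2 gives the corresponding pointwise asymptotics. For instance,
$$\lim_{n\to\infty}n^4\,\mu\big[j(0,\{1,2\})\,j(ne_3,\{1,2\})\big]=\frac{\alpha}{\pi^2}.\tag{1.4}$$

As an application, we show in Corollary 6.3 that
$$\alpha\ge\beta/2\qquad\text{if }c_1\le\beta\le c_2q^2,\text{ for every }\kappa\in(0,\infty].\tag{1.5}$$
In particular, the photon is present in $\mathbb Z_q$ gauge theory in this range. The same bound holds for every $q$ and large $\beta$, provided that $\kappa$ lies in the exponential decay regime of the XY model.

Let us comment on the proof. We tilt the model by a slowly varying background field. Correlation inequalities place the cost of the tilt between its quadratic approximation and a sum of costs in boxes of fixed size. This can be done in two ways: with imaginary tilts and wired boxes, or with real tilts and free boxes. Whenever the two bounds agree asymptotically, the fluctuations are Gaussian.

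The main step is to show that the wired bounds agree on co-closed forms and the free bounds agree on closed forms. For this we construct a sum of four square waves that is compatible with a group of axial and diagonal reflections having a bounded fundamental cell. Reflection positivity transfers information from constant fields to the square waves, and then to a single cell in infinite volume. A convexity argument joins the two sectors. No conservation law enters this argument.

Several tools are classical or adapted from earlier work. The correlation inequalities rest on Ginibre's duplication [13] and follow Messager, Miracle-Solé and Pfister [17] and Regev and Stephens-Davidowitz [21]; see also [8]. Reflection positivity and chessboard arguments go back to [7, 19]. Non-perturbative Gaussian limits were recently obtained for planar height functions in [4, 18], and we claim no novelty for the general idea of combining correlation inequalities with reflection positivity to this end. The proof of (1.5) combines a comparison with the Nishimori line, as in [11], with the minimal-weight decoding argument of [2].

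The article is structured as follows. Section 2 contains notation and basic facts. Section 3 introduces $\rho^\pm$ and proves the one-sided bounds. Section 4 identifies the covariance, and Section 5 estimates $\rho^\pm$. The main theorem and its applications are in Section 6. Two auxiliary results are proved in the Appendix.

Positive constants $c,C$ may change from line to line, while numbered constants are fixed. In Sections 5 and 6.2, and in the proof of Lemma 5.1, they are absolute unless a dependence is displayed. Elsewhere they may depend on the couplings and on the test form.

## 2. Preliminaries

In this section we introduce the finite-volume systems and record their reflection positivity and a uniqueness statement.

A lattice $k$-form is a function on oriented $k$-cells of $\mathbb Z^4$ that is odd under reversal of orientation. We write $d$ for the exterior derivative, $d^*$ for its adjoint, and $(\cdot,\cdot)$, $\|\cdot\|$ for the $\ell^2$ or $L^2$ product and norm. Thus $\theta_p=d\theta(p)$ and $\|f_N\|\le\|f\|$. The cell $(x,I)$ has *type* $I$ and center $x+\frac12\sum_{i\in I}e_i$. For $D\subset\mathbb R^4$, the form $a1_D$ is the restriction of $a$ to the plaquettes with center in $D$. Constant $2$-forms are identified with elements of $\Lambda^2\mathbb R^4$. We set $C_L=[0,L)^4$.

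A *system* consists of a finite set $U$ of plaquettes and a set of frozen edges. Put $\sigma_e=\delta_0$ if $e$ is frozen, and $\sigma_e=\sigma_\kappa$ otherwise. For a complex $2$-form $c$, Fourier expansion gives
$$Z(c):=\int e^{\beta\sum_{p\in U}\cos(\theta_p+c(p))}\prod_e\sigma_e(\mathrm d\theta(e))=\sum_{n\in\mathbb Z^U}e^{i(n,c)}\prod_{p\in U}I_{n(p)}(\beta)\prod_e\widehat\sigma_e(d^*n(e)).\tag{2.1}$$
The Bessel coefficients $I_k(\beta)$ and the Fourier coefficients $\widehat\sigma_e(k)$ are non-negative and even in $k$. Hence $Z(c)/Z(0)=E[e^{i(n,c)}]$ for a symmetric random form $n$, called the *flux*.

For real or purely imaginary $c$, set $F(c)=-\log(Z(c)/Z(0))$. Let $\langle\cdot\rangle$ be the expectation over $\theta$ at $c=0$. For real $a$, define
$$Q(a)=\partial_t^2F(ta)\big|_{t=0}=E[(n,a)^2]=\beta\sum_{p\in U}a(p)^2\langle\cos\theta_p\rangle-\Big\langle\Big(\sum_{p\in U}a(p)j(p)\Big)^2\Big\rangle .\tag{2.2}$$
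In particular $0\le Q(a)\le\beta\sum_{p\in U}a(p)^2$. We denote the associated bilinear form by $Q(a,b)$.

To a bounded set $D\subset\mathbb R^4$ we attach two systems, indexed by a sign $\varepsilon$.

- In the *wired* system ($\varepsilon=+$), $U$ consists of the plaquettes with center in $D$. An edge is frozen unless all plaquettes containing it belong to $U$.
- In the *free* system ($\varepsilon=-$), $U$ consists of the plaquettes whose four edges have their centers in $D$. No edge is frozen.

We write $F_D^\varepsilon$, $Q_D^\varepsilon$ and $\langle\cdot\rangle^\varepsilon_D$ accordingly. Let $A$ be a finitely supported integer $1$-form. By Ginibre's inequality [13], $\langle\cos(A,\theta)\rangle$ increases when plaquettes are added or edges are frozen, while $\langle\sin(A,\theta)\rangle=0$. Both systems therefore converge weakly as $D\uparrow\mathbb R^4$. The limits $\mu^\pm$ are Gibbs measures invariant under all lattice symmetries. On finitely supported forms, $F_D^\varepsilon$ and $Q_D^\varepsilon$ converge to limits given by
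$$e^{-F^\varepsilon(c)}=\mu^\varepsilon\Big[e^{\beta\sum_p(\cos(\theta_p+c(p))-\cos\theta_p)}\Big],\qquad Q^\varepsilon(a)=\beta\mu^\varepsilon[\cos\theta_p]\,\|a\|^2-\mu^\varepsilon[j(a)^2].\tag{2.3}$$
Thus $\mu^\varepsilon[j(a)^2]\le\beta\|a\|^2$, and $j(a)$ and $Q^\varepsilon(a)$ extend to $a\in\ell^2$.

A *mirror* is a hyperplane $H=\{\nu\cdot x=t\}$, where $\nu$ is $\pm e_i$ or $\pm e_i\pm e_k$ with $i\ne k$, and $t\in\frac12|\nu|^2\mathbb Z$. The reflection $\Theta$ in $H$ preserves $\mathbb Z^4$ and acts on forms by pull-back. A plaquette centered on $H$ is either contained in $H$ or bisected by it. Its orientation is preserved by $\Theta$ in the first case and reversed in the second.

**Lemma 2.1.** *Consider a $\Theta$-invariant system. If $g$ is finitely supported on plaquettes whose centers lie strictly on one side of $H$, then*
$$\langle j(g)j(\Theta g)\rangle\ge0\qquad\text{and}\qquad Q(g,\Theta g)\le0 .\tag{2.4}$$

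*Proof.* Let $\theta^0$ denote the variables on the edges contained in $H$, and $\theta',\theta''$ those on the edges centered in the two open half-spaces. Any other edge crosses $H$ and belongs only to bisected plaquettes. Bisected plaquettes have no edge contained in $H$.

Expand the weights of the bisected plaquettes in Fourier series, with index $n^\times$, and integrate over the crossing edges. This gives a non-negative combination of the functions $e^{i(d^*n^\times,\theta')}e^{i(d^*n^\times,\theta'')}$. Since $\Theta n^\times=-n^\times$, the second factor equals $e^{-i(d^*n^\times,\Theta\theta'')}$. For fixed $n^\times$ and $\theta^0$, the integrals over $\theta'$ and $\theta''$, with $j(g)$ and $j(\Theta g)$ inserted, are therefore complex conjugates. This proves the first inequality. The second follows from (2.2), because $g$ and $\Theta g$ have disjoint supports. ∎

The next statement adapts [17] and is proved in the Appendix.

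**Proposition 2.2.** *If $(\beta,\kappa)$ is regular, then $(\theta_p)_p$ has the same law under all translation-invariant Gibbs measures. Under this law, the covariance of $\cos\theta_p$ and $\cos\theta_{p'}$ tends to zero as the distance between $p$ and $p'$ tends to infinity.*

## 3. On the stiffness constants

In this section we derive the correlation inequalities, define $\rho^\pm$, and obtain one-sided bounds for slowly varying tilts.

For the first lemma, consider finitely many edges, finitely many integer $1$-forms $A_r$, and couplings $J_r\ge0$. For an integer $1$-form $\gamma$, put
$$Z_\gamma(c)=\int e^{-i(\gamma,\theta)}\exp\Big(\sum_rJ_r\cos\big((A_r,\theta)+c_r\big)\Big)\mathrm d\theta ,$$
with $\mathrm d\theta$ the normalized Haar measure. Define $F$ and $Q$ from $Z_0$ as before. Our systems are of this form, or are limits of such models. Indeed, freezing $e$ amounts to adding $J\cos\theta(e)$ and letting $J\to\infty$, and $\sigma_\kappa\to\sigma_\infty$ as $\kappa\to\infty$. All inequalities below pass to these limits.

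**Lemma 3.1.**

*i) For real $a$, the quantities $F(a)$, $-F(ia)$ and $Q(a)$ are non-decreasing in each $J_r$.*

*ii) If $x,y$ are purely imaginary, or if they are real and $\gamma=0$, then*
$$Z_\gamma(x)^2Z_0(y)^2\le Z_\gamma(x+y)Z_\gamma(x-y)Z_0(0)^2 .\tag{3.1}$$

*iii) On real vectors, $\frac12Q-F$ is convex and non-negative, and $-F(ia)\ge\frac12Q(a)$.*

*Proof.* The substitution $(\theta,\theta')=(\psi+\chi,\psi-\chi)$ preserves Haar measure. Using $\cos(s+t)+\cos(s-t)=2\cos s\cos t$ and expanding the exponential, we obtain
$$Z_\gamma(b+c)Z_0(b-c)=\sum_k\Omega_k(b)\Omega_k(c),\tag{3.2}$$
where $k$ ranges over multi-indices and
$$\Omega_k(c)=\int e^{-i(\gamma,\psi)}\prod_r\sqrt{\tfrac{(2J_r)^{k_r}}{k_r!}}\,\cos^{k_r}\big((A_r,\psi)+c_r\big)\,\mathrm d\psi .$$
This number is real if $c$ is imaginary, as one sees by replacing $\psi$ by $-\psi$. It is also real if $c$ is real and $\gamma=0$. Cauchy–Schwarz in (3.2), with $b=(x+y)/2$ and $c=(x-y)/2$, gives ii).

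Let $V_k$ be defined like $\Omega_k$, with $\gamma=0$ and an extra factor $\sin((A_r,\psi)+c_r)$ in the integrand. The same computation gives
$$\partial_{J_r}F(c)=\frac{2\sum_kV_k(c/2)^2}{Z_0(c)Z_0(0)} .$$
The number $V_k(c)$ is real for real $c$ and imaginary for imaginary $c$. This proves i).

For real vectors, (3.1) reads $F(x+y)+F(x-y)\le2F(x)+2F(y)$. Letting $y\to0$ shows that the Hessian of $F$ is everywhere at most $Q$. Thus $\frac12Q-F$ is convex. It is even and vanishes at $0$, so it is non-negative. Finally, (3.1) with $\gamma=0$ and $x=y=ia/2$ gives $-F(ia)\ge-4F(ia/2)$. Iteration yields the last claim. ∎

For real $a$, we set
$$\Psi_D^+(a)=-F_D^+(ia),\qquad\Psi_D^-(a)=-F_D^-(a),$$
and likewise in infinite volume. By Lemma 3.1 iii), for both signs,
$$\Psi^\varepsilon(a)\ge\tfrac\varepsilon2Q^\varepsilon(a).\tag{3.3}$$
For disjoint $D,D'$, the wired system on $D\cup D'$ splits into those on $D$ and $D'$ once further edges are frozen. The free system splits once some plaquettes are removed. Lemma 3.1 i) therefore gives
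$$\varepsilon Q^\varepsilon_{D\cup D'}(a)\le\varepsilon Q_D^\varepsilon(a)+\varepsilon Q^\varepsilon_{D'}(a)\qquad\text{if }D\cap D'=\varnothing,\tag{3.4}$$
and in the same way
$$\varepsilon Q^\varepsilon_{D'}(a)\le\varepsilon Q^\varepsilon_D(a)\qquad\text{if }D\subset D'\text{ and }a=a1_D.\tag{3.5}$$
Both statements also hold with $\Psi^\varepsilon$ in place of $\varepsilon Q^\varepsilon$.

A $2$-form $a$ is *periodic* if its group of periods has finite index in $\mathbb Z^4$. A *period box* is a set $z+\sum_{i=1}^4[0,1)v_i$, where the $v_i$ are linearly independent periods. With $|D|$ denoting volume, define $\overline Q^\varepsilon(a)$ by
$$\varepsilon\overline Q^\varepsilon(a)=\inf\big\{\varepsilon Q^\varepsilon_D(a)/|D|:\ D\text{ is a period box of }a\big\}.\tag{3.6}$$

**Lemma 3.2.** *If $D_n$ are bounded convex sets whose inradii tend to infinity, then*
$$\limsup_n\varepsilon Q^\varepsilon_{D_n}(a)/|D_n|\le\varepsilon\overline Q^\varepsilon(a).\tag{3.7}$$
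*Moreover, $\overline Q^\varepsilon$ is a quadratic form on periodic forms, and there are constants $\rho^\varepsilon\in[0,\beta]$, non-decreasing in $\beta$ and $\kappa$, such that*
$$\overline Q^\varepsilon(\omega)=\lim_{L\to\infty}L^{-4}Q^\varepsilon_{C_L}(\omega)=\rho^\varepsilon|\omega|^2\qquad\text{for all }\omega\in\Lambda^2\mathbb R^4.\tag{3.8}$$

*Proof.* Split $D_n$ into translates of a given period box and a remainder containing $o(|D_n|)$ plaquette centers. Then (3.4) gives (3.7). Together with (3.6), this shows that $\overline Q^\varepsilon(a)$ is the limit of $L^{-4}Q^\varepsilon_{C_L}(a)$ along any diverging sequence of $L$ for which $C_L$ is a period box. Taking $L=n!$ shows that $\overline Q^\varepsilon$ is quadratic.

On constant forms, $\overline Q^\varepsilon$ is invariant under lattice symmetries. Coordinate reflections remove the off-diagonal entries, and permutations make the diagonal entries equal. The monotonicity follows from Lemma 3.1 i). ∎

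**Proposition 3.3.** *For every continuous, compactly supported $2$-form $f$,*
$$\limsup_N\Psi^\varepsilon(f_N)\le\tfrac\varepsilon2\rho^\varepsilon\|f\|^2.\tag{3.9}$$
*Consequently, for every $f\in L^2$,*
$$\limsup_N\varepsilon Q^\varepsilon(f_N)\le\varepsilon\rho^\varepsilon\|f\|^2 .\tag{3.10}$$

*Proof.* Fix $L$. By (3.4) and (3.5), $\Psi^\varepsilon(f_N)$ is at most the sum of $\Psi^\varepsilon_{x+C_L}(f_N)$ over the $O(N^4)$ cubes with $x\in L\mathbb Z^4$ that meet the support of $f_N$. On such a cube, $f_N=N^{-2}(f(x/N)+o(1))$, uniformly in $x$. Also $\Psi^\varepsilon_{C_L}(a)=\frac\varepsilon2Q^\varepsilon_{C_L}(a)+O_L(\|a\|_\infty^3)$ as $a\to0$. Hence
$$\limsup_N\Psi^\varepsilon(f_N)\le\frac\varepsilon2\int L^{-4}Q^\varepsilon_{C_L}(f(z))\,\mathrm dz .$$
Letting $L\to\infty$ gives (3.9). The bound (3.10) follows from (3.3) and density, since $0\le Q^\varepsilon(f_N)\le\beta\|f\|^2$. ∎

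## 4. Reflections and the limiting covariance

The aim of this section is to show that (3.10) is sharp on closed forms when $\varepsilon=-$, and on co-closed forms when $\varepsilon=+$. We treat both cases together and drop the superscript $\varepsilon$.

By Lemma 2.1, if $D$ is $\Theta$-invariant and $g$ is supported strictly on one side of the mirror, then
$$\varepsilon Q_D(g+\varepsilon\Theta g)\le2\varepsilon Q_D(g)\le\varepsilon Q_D(g-\varepsilon\Theta g).\tag{4.1}$$
For an unbounded convex set $P$ and a finitely supported $g=g1_P$, we define $Q_P(g)=\lim_{D\uparrow P}Q_D(g)$. The limit exists by (3.5), and both (3.5) and (4.1) extend to such sets. In particular $Q_{\mathbb R^4}=Q$.

### 4.1. A chessboard estimate

We call a mirror *adapted* to $a$ if $\Theta a=\varepsilon a$ and $a$ vanishes on all plaquettes centered on the mirror.

**Lemma 4.1.** *Let $a$ be periodic and $r\in\{1,4\}$. Let $\nu_1,\dots,\nu_r$ be mutually orthogonal, and suppose that all hyperplanes $\{\nu_i\cdot x=t\}$ with $t\in t_i+\ell_i\mathbb Z$ are mirrors adapted to $a$. If $r=4$, let $P=\mathbb R^4$. If $r=1$, let $P=\mathbb R\nu_1+\sum_{i=2}^4[0,1)v_i$, where the $v_i$ are independent periods of $a$ orthogonal to $\nu_1$. Then the cell*
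$$K=P\cap\{t_i<\nu_i\cdot x<t_i+\ell_i\text{ for }i\le r\}$$
*satisfies*
$$\varepsilon Q_P(a1_K)\ge\varepsilon\overline Q(a)\,|K| .\tag{4.2}$$

*Proof.* Fix an integer $m\ge1$. Consider a box $B=P\cap\{s_i<\nu_i\cdot x<s_i',\ i\le r\}$ with $s_i,s_i'\in t_i+\ell_i\mathbb Z$. Let $B^m$ be obtained by extending each interval $(s_i,s_i')$ by $m\ell_i$ at both ends.

Let $B'$ be the box obtained by doubling $B$ across one of these walls. Then $a1_{B'}=a1_B+\varepsilon\Theta(a1_B)$, and $B'^m$ is $\Theta$-invariant. By (4.1) and (3.5),
$$\varepsilon Q_{B'^m}(a1_{B'})\le2\varepsilon Q_{B'^m}(a1_B)\le2\varepsilon Q_{B^m}(a1_B).$$

Double $K$ a total of $k\ge1$ times in each of the $r$ directions, and call the result $K_k$. The composition of two consecutive parallel reflections is a translation by a period of $a$. Hence the half-open version $D_k\supset K_k^m$ of $K_k^m$ is a period box. Using (3.5) once more, we obtain
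$$\varepsilon Q_{K^m}(a1_K)\ge2^{-kr}\varepsilon Q_{D_k}(a1_{K_k}).$$
As $k\to\infty$ with $m$ fixed, we have $|D_k|\sim2^{kr}|K|$ and
$$|Q_{D_k}(a)-Q_{D_k}(a1_{K_k})|\le2\beta\|a1_{D_k}\|\,\|a1_{D_k\setminus K_k}\|=o(2^{kr}).$$
Thus (3.6) gives $\varepsilon Q_{K^m}(a1_K)\ge\varepsilon\overline Q(a)|K|$. It remains to let $m\to\infty$. ∎

### 4.2. Square waves

If $\varepsilon=-$, let $y=x$ and let $\star$ be the identity. If $\varepsilon=+$, let $y=x-(\frac12,\frac12,\frac12,\frac12)$ and let $\star$ be the Hodge star on $\Lambda^2\mathbb R^4$, which anticommutes with reflections. In both cases $\{\nu\cdot y=t\}$ is a mirror for every integer $t$ and every mirror normal $\nu$. We write $y(p)$ for the center of $p$ in the coordinates $y$.

Let $T(s)=\operatorname{dist}(s,2\mathbb Z)$. For $\nu\in\mathcal V=\{e_1\pm e_3,\ e_2\pm e_3\}$, put
$$\omega_\nu=\star(\nu\wedge e_4),\qquad W_\nu(y)=T'(\nu\cdot y)\,\omega_\nu .$$
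Inspecting the two non-zero components of $\omega_\nu$, one finds in both cases that
$$\omega_\nu(p)\ne0\quad\Longrightarrow\quad\nu\cdot y(p)\in\mathbb Z+\tfrac12.\tag{4.3}$$
For an integer $\ell\ge1$, we can therefore define a periodic lattice form by
$$a_{\nu,\ell}(p)=T'(\nu\cdot y(p)/\ell)\,\omega_\nu(p).$$

**Lemma 4.2.** *For all $\nu\in\mathcal V$ and $\ell\ge1$, one has $\varepsilon\overline Q(a_{\nu,\ell})\ge\varepsilon\rho|\omega_\nu|^2$.*

*Proof.* Reflections in hyperplanes normal to $\nu$ map $\omega_\nu$ to $\varepsilon\omega_\nu$. By (4.3), the mirrors $\{\nu\cdot y\in\ell\mathbb Z\}$ are adapted to the constant form $\omega_\nu$. Let $P$ be a prism as in Lemma 4.1 with axis $\nu$, and set
$$K_k=P\cap\{0<\nu\cdot y<2^k\ell\},\qquad g_k=a_{\nu,\ell}1_{K_k}.$$
Since $g_0=\omega_\nu1_{K_0}$, Lemma 4.1 gives $\varepsilon Q_P(g_0)\ge\varepsilon\rho|\omega_\nu|^2|K_0|$.

The function $T'$ is odd about every integer. Hence $g_{k+1}=g_k-\varepsilon\Theta g_k$ for the mirror $\{\nu\cdot y=2^k\ell\}$. By (3.5) and the second inequality of (4.1),
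$$\varepsilon Q_{K_k}(a_{\nu,\ell})\ge\varepsilon Q_P(g_k)\ge2^k\varepsilon Q_P(g_0)\ge\varepsilon\rho|\omega_\nu|^2|K_k| .$$
Let $k$ and the inradius of the cross-section of $P$ tend to infinity, and apply (3.7). ∎

### 4.3. A test form with bounded support

We now superpose the four waves. Let
$$h(y)=b(y_1,y_3)-b(y_2,y_3),\qquad b(s,t)=T(s+t)-T(s-t).$$
The function $b$ is $2$-periodic in each variable and odd in $t$. Since $T(1-s)=1-T(s)$, it also satisfies $b(1-s,t)=b(s,t)$. It follows that $h$ is odd under reflection in each hyperplane of the first three families in
$$\{y_1-y_2\in2\mathbb Z\},\qquad\{y_1+y_2\in1+2\mathbb Z\},\qquad\{y_3\in\mathbb Z\},\qquad\{y_4\in\mathbb Z\}.\tag{4.4}$$
It does not depend on $y_4$. Therefore the form
$$W=\star(dh\wedge e_4)=W_{e_1+e_3}-W_{e_1-e_3}-W_{e_2+e_3}+W_{e_2-e_3}\tag{4.5}$$
satisfies $\Theta W=\varepsilon W$ for all hyperplanes in (4.4). The four families are mutually orthogonal and bound the cell
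$$K=\{0<y_1-y_2<2,\ \ |y_1+y_2|<1,\ \ 0<y_3<1,\ \ 0<y_4<1\}.$$

**Proposition 4.3.** *The form $g=W1_K$ satisfies $Q(g_N)\to\rho\|g\|^2$.*

*Proof.* For $s\in\{-1,1\}^{\mathcal V}$, write $W^s=\sum_\nu s_\nu W_\nu$ and $a^s_\ell=\sum_\nu s_\nu a_{\nu,\ell}$. Let $M_s$ be the spatial average of $|W^s|^2$.

Split the period box $C_{2\ell L}$ into translates of $C_L$. On all but a fraction $O(L/\ell)$ of them, $a^s_\ell$ is constant. Applying (3.4), and letting first $\ell$ and then $L$ tend to infinity, we find
$$\limsup_{\ell\to\infty}\ \varepsilon\big(\overline Q(a_\ell^s)-\rho M_s\big)\le0\qquad\text{for every }s.$$
On the other hand, cross terms cancel upon summing over $s$, and Lemma 4.2 gives
$$\sum_s\varepsilon\big(\overline Q(a^s_\ell)-\rho M_s\big)=16\sum_\nu\varepsilon\big(\overline Q(a_{\nu,\ell})-\rho|\omega_\nu|^2\big)\ge0 .$$
Thus $\overline Q(a^s_\ell)\to\rho M_s$ for every $s$. Let $a_\ell$ correspond to the signs in (4.5). Since $|W|$ is invariant under the reflections in (4.4), we obtain
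$$\overline Q(a_\ell)\,|K|\longrightarrow\rho\|g\|^2.\tag{4.6}$$

We claim that the hyperplanes (4.4), dilated by $\ell$, are adapted to $a_\ell$. By (4.3), each component of $W(\cdot/\ell)$ is continuous at the centers of the plaquettes of its own type. Hence $\Theta a_\ell=\varepsilon a_\ell$. It remains to examine the plaquettes centered on these mirrors.

- If $\varepsilon=-$, the symmetry forces $a_\ell$ to vanish on those contained in a mirror. The bisected ones have type $\{1,2\}$, and $W$ has no such component.
- If $\varepsilon=+$, the symmetry forces $a_\ell$ to vanish on the bisected ones. Those contained in a mirror have type $\{3,4\}$, and $W$ has no such component.

Lemma 4.1 with $r=4$ now yields
$$\varepsilon Q\big(\ell^{-2}a_\ell1_{\{y\in\ell K\}}\big)\ge\varepsilon\overline Q(a_\ell)|K|.$$
As $g$ is piecewise constant on finitely many polytopes, $\|\ell^{-2}a_\ell1_{\{y\in\ell K\}}-g_\ell\|\to0$, where $g_\ell$ is given by (1.2). By (4.6), $\liminf_N\varepsilon Q(g_N)\ge\varepsilon\rho\|g\|^2$. The reverse bound is (3.10). ∎

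We now restore the superscripts.

**Proposition 4.4.** *Let $f\in L^2$ be closed if $\varepsilon=-$, and co-closed if $\varepsilon=+$. Then, for every $f'\in L^2$,*
$$Q^\varepsilon(f_N,f'_N)\longrightarrow\rho^\varepsilon(f,f').\tag{4.7}$$

*Proof.* The quadratic forms $B_N(f)=\varepsilon(\rho^\varepsilon\|f\|^2-Q^\varepsilon(f_N))$ are uniformly bounded on $L^2$, and $\liminf_NB_N(f)\ge0$ for every $f$ by (3.10). Let $\mathcal Z=\{f:B_N(f)\to0\}$. Considering $f+tf'$ for small $t$ of either sign shows that $B_N(f,f')\to0$ for $f\in\mathcal Z$ and $f'\in L^2$. Hence $\mathcal Z$ is a closed linear subspace, on which (4.7) holds.

Each $B_N$ is invariant under coordinate permutations and under translations in $N^{-1}\mathbb Z^4$. Since translations act continuously on $L^2$, the space $\mathcal Z$ is invariant under permutations and under all translations.

By Proposition 4.3, $g\in\mathcal Z$. Since $h$ vanishes on the first three families of walls, we have $g=\star(d(h1_K)\wedge e_4)$ in the sense of distributions. The function $h1_K$ has compact support and equals $2$ at the center of $K$. Its Fourier transform is therefore analytic and non-zero almost everywhere.

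Suppose that $f'$ is orthogonal to all translates and permutations of $g$. Then, for almost every $k$, the vector $\widehat{f'}(k)$ is orthogonal to $\star(k\wedge e_l)$ for $l=1,\dots,4$. This means that $f'$ is orthogonal to all closed forms if $\varepsilon=-$, and to all co-closed forms if $\varepsilon=+$. These forms thus belong to $\mathcal Z$. ∎

## 5. Bounds on the stiffness constants

In this section we bound $\rho^+$ from below and $\rho^-$ from above. These estimates are needed only for Corollary 6.3. They rely on the following decoding lemma, which is proved in the Appendix.

Let $V$ be a set of $3$-cells or a set of edges. Declare two of its elements adjacent if their centers are at sup-distance at most $1$. Let $\mathcal M$ be a group of finitely supported integer functions on $V$. The *components* of $m\in\mathcal M$ are its restrictions to the connected components of its support, and we assume that they belong to $\mathcal M$.

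Let $\xi$ be a real $2$-form supported on a finite set $U$. Let $Y$ be the restriction to $V$ of $d\xi$ or of $d^*\xi$, respectively. Choose $m(\xi)\in\mathcal M$ to minimize $\|Y-m\|_1$. Ties are broken by taking $Y-m$ lexicographically smallest for a fixed enumeration of $V$. Note that the residual $Y-m(\xi)$ depends only on the coset $Y+\mathcal M$.

**Lemma 5.1.** *The minimizer $m(\xi)$ is well defined. Suppose that the $\xi(p)$, $p\in U$, are independent and satisfy $E[e^{\lambda|\xi(p)|}]\le4$ for some $\lambda\ge c_3$. Let $\phi$ be a real function with $|\phi(m)|\le\|m\|_1^3$ for all $m\in\mathcal M$ with connected support. Then*
$$\operatorname{Var}\Big(\sum_{m'\text{ component of }m(\xi)}\phi(m')\Big)\le Ce^{-c\lambda}|U| .\tag{5.1}$$

### 5.1. The wired constant

**Proposition 5.2.** *For all $\beta,\kappa,q$, one has $\rho^+\ge\beta-C$.*

*Proof.* By monotonicity we may take $\kappa=0$, and we may assume that $\beta$ is large. Consider the wired system on $C_L$, with plaquette set $U$, and let $a=(e_1\wedge e_2)1_{C_L}$. Let $\vartheta(p)\in(-\pi,\pi]$, $p\in U$, be independent with density proportional to $e^{\beta\cos t}$.

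Call a function on $\mathbb T^U$ *invariant* if it is unchanged by adding $d\theta$, for every $\theta$ vanishing on the frozen edges. Averaging over $\theta$ shows that an invariant function has the same law under $\vartheta$ as under the probability density proportional to $Z=Z(0)e^{-F}$.

We will construct a measurable invariant $\Phi:\mathbb T^U\to\mathbb T$ with $\Phi(\cdot+ta)=\Phi+L^2t$, and a real random variable $X$, such that
$$\Phi(\vartheta)=X\bmod2\pi,\qquad\operatorname{Var}X\le v:=\beta^{-1}+C\beta^{-2}.\tag{5.2}$$
Let us first see how this proves the claim. Subtracting a constant, we may assume $E[X]=0$. Integration by parts against the density $e^{-F}$, together with Lemma 3.1 iii), gives
$$L^2E[\cos\Phi]=E[\sin\Phi\ \partial_aF],\qquad E[(\partial_aF)^2]=E[\partial_a^2F]\le Q^+_{C_L}(a).$$
By Cauchy–Schwarz,
$$L^{-4}Q^+_{C_L}(a)\ge\frac{E[\cos X]^2}{E[\sin^2X]}\ge\frac{(1-v/2)^2}{v}\ge\beta-C,$$
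and we conclude with (3.8).

We turn to the construction. Let $\Sigma$ be the complex of cells contained in $\mathbb R^2\times[0,L-1]^2$, and let $\Gamma=\{0,\dots,L-1\}^2$. Let $\eta$ be a finitely supported closed $3$-form on $\Sigma$. To each edge $(z,z+e_k)$ of $\Gamma$, $k\in\{3,4\}$, assign the number
$$\sum_{x_1,x_2}\eta\big((x_1,x_2,z),\{1,2,k\}\big).$$
Since $d\eta=0$, these numbers are the increments of a unique function $w_\eta$ on $\Gamma$ with $w_\eta(0)=0$. Let $H(\eta)$ be the average of $w_\eta$ over $\Gamma$.

For a finitely supported $2$-form $\xi$, let $S_z(\xi)$ be its sum over the plane $\mathbb Z^2\times\{z\}$, and let $\overline S(\xi)$ be the average of $S_z(\xi)$ over $z\in\Gamma$. Then $H(d\xi)=\overline S(\xi)-S_0(\xi)$.

Take $\xi=\vartheta/2\pi$, and let $\mathcal M$ be the group of finitely supported closed integer $3$-forms on $\Sigma$. It is stable under taking components, because the faces of a $4$-cell are mutually adjacent. Define
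$$\Phi=2\pi\big(S_0(\xi)+H(d\xi-m(\xi))\big)=2\pi\big(\overline S(\xi)-H(m(\xi))\big)\quad\bmod2\pi .$$
The residual $d\xi-m(\xi)$ is unchanged if we add to $\xi$ an integer form, a form $d\theta/2\pi$, or a multiple of $a$, which is closed on $\Sigma$. These operations change $S_0$ by an integer, by $0$, and by $L^2$ times that multiple, respectively. So $\Phi$ is well defined, invariant, and has the required shift property.

Let $m\in\mathcal M$ have connected support, and put $s=\|m\|_1$. The function $w_m$ is integer valued and has oscillation at most $s$. Its non-zero increments lie within a rectangle having at most $s+1$ vertices per side. If $s+1<L$, the complement of that rectangle in $\Gamma$ is connected, so $w_m$ is constant there. Hence
$$\operatorname{dist}(H(m),\mathbb Z)\le Cs^3L^{-2}.$$
This bound is trivial if $s+1\ge L$.

Let $\phi(m)$ be $H(m)$ minus a nearest integer, and set $X=2\pi(\overline S(\xi)-\sum\phi(m'))$, where the sum runs over the components of $m(\xi)$. By Laplace's method,
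$$\operatorname{Var}(2\pi\overline S(\xi))=\operatorname{Var}\vartheta(p)\le\beta^{-1}+C\beta^{-2}.$$
Since $1-\cos t\ge2t^2/\pi^2$ on $[-\pi,\pi]$, Lemma 5.1 applies with $\lambda=c\sqrt\beta$. It bounds the variance of $\sum\phi(m')$ by $CL^{-4}e^{-c\sqrt\beta}|U|\le Ce^{-c\sqrt\beta}$. This proves (5.2). ∎

### 5.2. The free constant

Let $\kappa_{XY}>0$ be the supremum of the inverse temperatures at which the two-point function of the XY model on $\mathbb Z^4$, with free boundary conditions, decays exponentially.

**Proposition 5.3.**

*i) If $\beta\ge1$ and $q\ge c_3\sqrt\beta$, then $\rho^-\le Cq^2e^{-cq/\sqrt\beta}$ for every $\kappa$.*

*ii) If $\kappa<\kappa_{XY}$, then $\rho^-\le C(\kappa)q^2$ for every $\beta$.*

*Proof.* i) By monotonicity we may take $\kappa=\infty$. Consider the free system on $C_L$, and let $a=e_1\wedge e_2$. Let $n(p)$, $p\in U$, be independent with law $e^{-\beta}I_k(\beta)$, $k\in\mathbb Z$. By (2.1), the flux has the law of $n$ conditioned on $d^*n\equiv0\pmod q$.

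Likewise, $Z_\gamma(c)/Z_\gamma(0)$ is the characteristic function of $n$ conditioned on $d^*n\equiv\gamma$, whenever this event has positive probability. Expand (3.1), with $x=0$ and $y=ita$, to second order in $t$. This shows that the conditional variance of $(n,a)$ is smallest for $\gamma=0$. Therefore
$$Q^-_{C_L}(a)\le\operatorname{Var}\big((n,a)-R\big)\qquad\text{for every function }R\text{ of }d^*n\bmod q.\tag{5.3}$$

Take $\xi=n/q$, and let $\mathcal M$ consist of the finitely supported integer $1$-forms $m$ with $d^*m=0$. This group is stable under taking components. Since $E[e^{tn(p)}]=e^{\beta(\cosh t-1)}$, the moment condition of Lemma 5.1 holds with $\lambda=q/\sqrt\beta$.

Write $a=d\varphi$, where $\varphi(x,\{2\})=x_1$ and the other components of $\varphi$ vanish. Then $R=q(\varphi,d^*\xi-m(\xi))$ is a function of $d^*n\bmod q$, and
$$(n,a)-R=q(\varphi,m(\xi)).$$
Every $m\in\mathcal M$ satisfies $\sum_xm(x,\{2\})=0$. If its support is connected, we may thus recenter $\varphi$ to get $|(\varphi,m)|\le\|m\|_1^2$. The claim follows from (5.3) and Lemma 5.1.

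ii) Let $\varphi$ be a finitely supported $1$-form, and consider the free system on a large closed lattice cube. The substitution $\theta\mapsto\theta-\varphi$ turns the tilt $d\varphi$ of the plaquette terms into the tilt $-q\varphi$ of the terms $\kappa\cos q\theta(e)$.

By Lemma 3.1 i), the corresponding quadratic form increases as $\beta\to\infty$. In that limit $\theta=d\zeta$ for a function $\zeta$ on the vertices, and $s=q\zeta$ is an XY model at inverse temperature $\kappa$. Passing to infinite volume, we obtain
$$Q^-(d\varphi)\le q^2Q_{XY}(\varphi),\qquad Q_{XY}(\varphi)=\kappa\sum_e\varphi(e)^2\langle\cos ds(e)\rangle-\kappa^2\Big\langle\Big(\sum_e\varphi(e)\sin ds(e)\Big)^2\Big\rangle .$$

Given all the $\cos s_x$, the signs of the $\sin s_x$ form a ferromagnetic Ising model. Expanding the sines of the differences, we find
$$|\langle\sin ds(e)\sin ds(e')\rangle|\le\sum_{x\in e,\ x'\in e'}\langle\sin s_x\sin s_{x'}\rangle .$$
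The right side decays exponentially, so $Q_{XY}$ has a smooth, non-negative matrix symbol. As $Q_{XY}$ vanishes on gradients, this symbol annihilates $(e^{ik_l}-1)_l$. It therefore vanishes at $k=0$, and by non-negativity it is $O(|k|^2)$. Hence $Q_{XY}(\varphi)\le C(\kappa)\|\nabla\varphi\|^2$.

Finally, take $\varphi=N^{-1}\varphi_0(\cdot/N)$, where $\varphi_0$ is a fixed smooth, compactly supported $1$-form with $d\varphi_0\ne0$. By (3.10), $\rho^-\|d\varphi_0\|^2\le C(\kappa)q^2\|\nabla\varphi_0\|^2$. ∎

## 6. Scaling limit

In this section we state and prove the main result, and then derive (1.4) and (1.5).

### 6.1. Proof of the scaling limit

**Theorem 6.1.** *Let $q\ge1$, $\beta>0$ and $\kappa\in(0,\infty]$, and suppose that $(\beta,\kappa)$ is regular. Let $\mu$ be a translation-invariant Gibbs measure, and put $u=\beta\mu[\cos\theta_p]$ and $\alpha=\rho^+-\rho^-$. Then $0\le\rho^-\le\rho^+\le u$. For every $2$-form $f\in L^2(\mathbb R^4)$, the variable $j(f_N)$ converges in law to a centered Gaussian variable with variance*
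$$\mathcal C(f)=(u-\rho^+)\|f\|^2+\alpha\|\Pi f\|^2,\tag{6.1}$$
*and $\mu[j(f_N)^2]\to\mathcal C(f)$.*

By linearity, the convergence holds jointly for finitely many test forms.

*Proof.* By Proposition 2.2 and (2.3), we have $F^+=F^-=:F$ and $Q^+=Q^-=:Q$, and both may be computed under $\mu$. Proposition 4.4 gives
$$Q(f_N)\longrightarrow\mathcal Q(f):=\rho^-\|\Pi f\|^2+\rho^+\|f-\Pi f\|^2 .\tag{6.2}$$
The two cases of (3.10) imply $\rho^-\le\rho^+$, and the bound $Q(a)\le u\|a\|^2$ implies $\rho^+\le u$. By (2.3), the variance of $j(f_N)$ tends to $u\|f\|^2-\mathcal Q(f)=\mathcal C(f)$.

Since $\mu[j(f_N)^2]\le\beta\|f\|^2$, it suffices to prove the convergence in law for a dense set of $f$. We may thus assume that $f=f^-+f^+$, where both summands are smooth and compactly supported, $f^-$ is closed and $f^+$ is co-closed. Combining (3.3), (3.9) and (6.2), we obtain
$$\Psi^\varepsilon(tf^\varepsilon_N)\longrightarrow\tfrac\varepsilon2t^2\mathcal Q(f^\varepsilon),\qquad t\in\mathbb R.\tag{6.3}$$

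Set $R=\frac12Q-F$. For $\varepsilon=-$, (6.3) states that $R(tf_N^-)\to0$. For $\varepsilon=+$, consider the entire functions $z\mapsto e^{-F(zf_N^+)}$ defined by (2.3). By the flux representation (2.1), their modulus is at most $\exp\Psi^+((\operatorname{Im}z)f_N^+)$. Freezing all edges bounds this by
$$\exp\Big(\beta\sum_p\big(\cosh((\operatorname{Im}z)f^+_N(p))-1\big)\Big),$$
which is locally bounded in $z$, uniformly in $N$. By (6.3), these functions converge to $\exp(-\frac12z^2\mathcal Q(f^+))$ on the imaginary axis. Vitali's theorem extends the convergence to real $z$, so $R(tf_N^+)\to0$ as well.

By Lemma 3.1 iii), $R$ is convex and non-negative. Hence
$$0\le R(tf_N)\le\tfrac12R(2tf_N^-)+\tfrac12R(2tf_N^+)\longrightarrow0,$$
that is, $F(tf_N)\to\frac12t^2\mathcal Q(f)$ for all real $t$.

Since $\sum_p|f_N(p)|^3=O(N^{-2})$, a Taylor expansion in (2.3) gives
$$e^{-F(-tf_N)}=(1+o(1))\,\mu\big[e^{tj(f_N)-t^2Y_N/2}\big],\qquad Y_N=\beta\sum_pf_N(p)^2\cos\theta_p .$$
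The variables $Y_N$ are uniformly bounded, and by Proposition 2.2 they converge to $u\|f\|^2$ in probability. The same identity with $2t$ in place of $t$ shows that $e^{tj(f_N)}$ is bounded in $L^2(\mu)$. It follows that
$$\mu\big[e^{tj(f_N)}\big]\longrightarrow\exp\big(\tfrac12t^2(u\|f\|^2-\mathcal Q(f))\big)=\exp\big(\tfrac12t^2\mathcal C(f)\big)$$
for every real $t$. This finishes the proof. ∎

### 6.2. Applications of Theorem 6.1

Away from the origin, $\Pi$ has the kernel
$$\mathcal K_{ij,kl}(x)=-\big(\delta_{jl}\partial_i\partial_k-\delta_{jk}\partial_i\partial_l-\delta_{il}\partial_j\partial_k+\delta_{ik}\partial_j\partial_l\big)\frac1{4\pi^2|x|^2}.$$
In particular, $\mathcal K_{12,12}(ne_3)=\pi^{-2}n^{-4}$.

**Theorem 6.2.** *In the setting of Theorem 6.1, as $|x|\to\infty$,*
$$G_{IJ}(x):=\mu[j(0,I)\,j(x,J)]=\alpha\,\mathcal K_{IJ}(x)+o(|x|^{-4}).\tag{6.4}$$

*Proof.* Let $M(r)=\sup\{|G_{IJ}(x)|:|x|\ge r,\ I,J\}$, so that $M(r)\le\beta^2$. We first show that, for large $|x|$ and every lattice neighbor $x'$ of $x$,
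$$|G_{IJ}(x')-G_{IJ}(x)|\le C|x|^{-1}M(c|x|).\tag{6.5}$$

Fix a mirror $\{\nu\cdot z=t\}$, and let $\tau$ be the translation by $\nu$. By Lemma 2.1,
$$[g,g']=\mu[j(g)j(\Theta g')]$$
is a non-negative symmetric bilinear form on forms finitely supported in $\{\nu\cdot z>t\}$. The operator $\tau$ is symmetric for this form. It is non-negative, since $\Theta\tau$ is the reflection in the preceding parallel mirror. It is a contraction, by iterating Cauchy–Schwarz and using that $[g,\tau^kg]$ is bounded in $k$. The spectral theorem gives $\|\tau^{k+1}-\tau^k\|\le1/(k+1)$.

Suppose that $\nu\cdot x\ge|x|/4$. Choose $t$ within distance $1$ of $\nu\cdot x/3$, and let $k=\lfloor\nu\cdot x/(3|\nu|^2)\rfloor$. Let $g$ be the indicator of the plaquette $(x-k\nu,J)$, and let $g'$ be the reflection of the indicator of $(0,I)$. Both lie at distance at least $c|x|$ from the mirror, so $[g,g]$ and $[g',g']$ are at most $M(c|x|)$. Therefore
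$$|G_{IJ}(x+\nu)-G_{IJ}(x)|=\big|[(\tau^{k+1}-\tau^k)g,g']\big|\le C|x|^{-1}M(c|x|).$$
Let $|x_i|$ be a largest coordinate of $x$. With signs matching those of the coordinates of $x$, the vectors $\pm e_i$ and $\pm e_i\pm e_l$, $l\ne i$, satisfy $\nu\cdot x\ge|x|/2$. Every coordinate vector is a signed sum of at most two of them. Applying the last bound at points within bounded distance of $x$ gives (6.5).

Next, average $G_{IJ}(x+z-z')$ over $z,z'\in C_s\cap\mathbb Z^4$. By Cauchy–Schwarz and the bound $\mu[j(a)^2]\le\beta\|a\|^2$, the result has modulus at most $\beta s^{-4}$. Take $s=\lceil\delta|x|\rceil$ with $\delta$ small, and use (6.5). For some $c_4\in(0,1)$ and all $r\ge r_0(\delta)$, we obtain
$$M(r)\le\beta(\delta r)^{-4}+C\delta M(c_4r).$$
Choosing $\delta$ with $C\delta\le c_4^4/2$ and iterating shows that $r^4M(r)$ is bounded.

By (6.5) and the Arzelà–Ascoli theorem, every subsequence of $N^4G_{IJ}(\lfloor N\cdot\rfloor)$ has a further subsequence converging locally uniformly on $\mathbb R^4\setminus\{0\}$ to a continuous function. Polarizing (6.1) and using test forms with disjoint supports identifies the limit as $\alpha\mathcal K_{IJ}$. This proves (6.4). ∎

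Thus the limit is a pure white noise exactly when the correlations of $j$ are $o(|x|^{-4})$. The estimates of Section 5 show that the other alternative occurs.

**Corollary 6.3.** *One has $\rho^+-\rho^-\ge\beta/2$ in each of the following cases:*

*i) $c_1\le\beta\le c_2q^2$ and $\kappa\in(0,\infty]$;*

*ii) $q\ge1$, $0<\kappa<\kappa_{XY}$ and $\beta\ge C(\kappa)q^2$.*

*At every regular point of these regions, the scaling limit has a non-zero Maxwell component.*

*Proof.* By Proposition 5.2, $\rho^+\ge3\beta/4$ for large $\beta$. In case i), put $\lambda=q/\sqrt\beta\ge c_2^{-1/2}$. Proposition 5.3 i) gives $\rho^-\le C\beta\lambda^2e^{-c\lambda}$, which is at most $\beta/4$ if $c_2$ is small. Case ii) follows from Proposition 5.3 ii). ∎

**Remark 6.4.** Regularity enters only through Proposition 2.2. At a non-regular point, Proposition 4.4 still determines the limiting covariance of $\mu^+$ on co-closed forms and that of $\mu^-$ on closed forms, but we do not obtain the full limit of either measure. We also do not determine the exact region where $\alpha>0$, nor its relation to the behavior of Wilson loops.

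## Appendix A. Proofs of Proposition 2.2 and Lemma 5.1

*Proof of Proposition 2.2.* Let $\theta$ be distributed according to the wired system on $D$. Let $\theta'$ be independent of $\theta$ and distributed according to the same system, but with arbitrary admissible values $\tau$ on the frozen edges. Write $\theta=\psi-\chi$ and $\theta'=\psi+\chi$, with $\psi=\chi=\tau/2$ on the frozen edges.

As in (3.2), the joint weight integrates $G(\psi)G(\chi)$ to a non-negative number for every real continuous $G$. For integer $1$-forms $A,B$ and real $t$, take
$$G(\psi)=\sin(A,\psi)\,e^{\frac t2\cos2(B,\psi)}\qquad\text{or}\qquad G(\psi)=\sin(A,\psi)+t\cos(A,\psi).$$
This gives
$$E\big[(\cos(A,\theta)-\cos(A,\theta'))\,e^{t\cos(B,\theta)\cos(B,\theta')}\big]\ge0,\tag{A.1}$$
$$E\big[\cos(A,\theta)-\cos(A,\theta')+2t\sin(A,\theta')\big]+2t^2\ge0 .\tag{A.2}$$
The case $\kappa=\infty$ follows by taking a limit. Averaging over $\tau$ and letting $D\uparrow\mathbb R^4$, we see that both inequalities hold when $\theta\sim\mu^+$ and $\theta'\sim\mu$, for any Gibbs measure $\mu$. In particular,
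$$\Delta(A):=\mu^+[\cos(A,\theta)]-\mu[\cos(A,\theta)]\ge0.$$

Now let $\mu$ be translation invariant. Its plaquette energy $\sum_I\mu[\cos\theta_{(0,I)}]$ is a subgradient of the pressure in $\beta$; see [12, Chapter 16]. At a regular point, we thus have $\Delta(B)=0$ whenever $B$ is the boundary of a plaquette.

Suppose also that $\Delta(A)=0$. Then the left side of (A.1) vanishes at $t=0$, and hence so does its derivative there. We have $\mu[\cos(B,\theta)]=\mu^+[\cos(B,\theta)]$, and this number is positive by comparison with a system consisting of one plaquette. It follows that $\Delta(A+B)+\Delta(A-B)=0$, so both terms vanish.

By induction, $\Delta(A)=0$ for every integer combination $A$ of plaquette boundaries. For such $A$, (A.2) with small $t$ gives $\mu[\sin(A,\theta)]=0$. The laws of $(\theta_p)_p$ under $\mu$ and $\mu^+$ therefore have the same Fourier coefficients.

For the second claim, let $X_D$ be the conditional expectation of $\cos\theta_p$ under $\mu^+$, given the edges that are frozen in the wired system on $D$. By (A.1) with $t=0$, we have $X_D\le\langle\cos\theta_p\rangle^+_D$. This upper bound converges to $\mu^+[\cos\theta_p]=\mu^+[X_D]$. Hence $X_D$ converges to a constant in $L^1$, which implies the decay of the covariances. ∎

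*Proof of Lemma 5.1.* Deleting a component of $m$ with support $S$ strictly decreases $\|Y-m\|_1$ unless
$$\|m1_S\|_1\le2\|Y1_S\|_1.\tag{A.3}$$
Since $Y$ has finite support, only finitely many $m$ satisfy (A.3) for all their components. Thus $m(\xi)$ is well defined, and its components satisfy (A.3).

Resample $\xi(p)$ to obtain $\xi'$ and $Y'$, and write $m=m(\xi)$ and $\widetilde m=m(\xi')$. Let $S$ be a connected component of $\operatorname{supp}m\cup\operatorname{supp}\widetilde m$. The restrictions $m1_S$ and $\widetilde m1_S$ belong to $\mathcal M$.

If $Y=Y'$ on $S$, exchanging these restrictions changes the two costs by opposite amounts, and likewise the two residuals. By optimality and the tie-breaking rule, $m=\widetilde m$ on $S$. The cells where $Y\ne Y'$ are incident to $p$, and hence mutually adjacent. So $m$ and $\widetilde m$ differ on at most one component $S$, which contains a cell incident to $p$.

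Put $s=\|m1_S\|_1+\|\widetilde m1_S\|_1$, with $s=0$ if there is no such component. Then $|S|\le s$, and resampling changes the sum in (5.1) by at most $s^3$. Each cell of $V$ is incident to six plaquettes, and each plaquette to at most four cells of $V$. By (A.3),
$$s\le16\Big(|\xi'(p)|+\sum_{p'\text{ incident to }S}|\xi(p')|\Big).$$
There are at most $C^r$ connected sets with at most $r$ cells that contain a cell incident to $p$. A union bound and the exponential Chebyshev inequality give
$$P[s=r]\le C^r\,4^{6r+1}e^{-\lambda r/16},\qquad r\ge1 .$$
For $\lambda\ge c_3$ with $c_3$ large, this implies $E[s^6]\le Ce^{-c\lambda}$. The Efron–Stein inequality now yields (5.1). ∎
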